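\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\X}{\mathcal X}
\newcommand{\N}{\mathcal N}
\newcommand{\Hl}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathbb M}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\begin{document}

\title{Heat kernel estimates for non-self-adjoint operators\\ on covering manifolds and their connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, on any non-parabolic normal covering of a closed manifold, the heat kernel of any periodic elliptic operator, with an arbitrary drift, satisfies $p(t,x,x)\le Ct^{-3/2}e^{-\lambda_0t}$ for $t\ge1$. Here $\lambda_0$ is the generalized principal eigenvalue. The exponent $3/2$ is optimal, and the bound fails on every parabolic covering. We obtain the same bound for the return probability of every irreducible random walk on a non-amenable group, with no symmetry or moment assumption. As an application, we estimate the heat kernel at the center of a connected sum of covering manifolds.
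\end{abstract}

\tableofcontents

\section{Introduction}

Consider on a Riemannian manifold $M$ an operator
\[
L=\Delta+b\cdot\nabla+\V,
\]
where $b$ is a smooth vector field and $\V$ is a smooth real function. Its heat kernel $p(t,x,y)$ is the smallest positive fundamental solution of $\partial_tu=Lu$. For the Laplacian on $\mathbb R^3$ and on the hyperbolic space $\mathbb H^3$ one has, respectively,
\[
p(t,x,x)=(4\pi t)^{-3/2}\qquad\text{and}\qquad p(t,x,x)=(4\pi t)^{-3/2}e^{-t}.
\]
We show that the power $t^{-3/2}$ in these formulas is the slowest one possible on a non-parabolic periodic manifold, whatever the lower order terms are.

How the geometry at infinity determines the decay of $p(t,x,x)$ is well understood for the Laplacian on manifolds that satisfy the Li--Yau estimate \cite{LY}, and on many finite connected sums of such manifolds. Grigor'yan and Saloff-Coste \cite{GS} treated non-parabolic sums, and Grigor'yan, Ishiwata and Saloff-Coste \cite{GIS} treated parabolic ones. For instance, the rate is $1/t$ on $\mathbb R^2\#\mathbb R^2$ and $1/(t\log^2t)$ on $\mathbb R^3\#(\mathbb R^2\times\mathbb S^1)$.

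Much less is known for infinite connected sums, such as the universal covering of a connected sum of closed manifolds, and for normal coverings in general. Let $\Gamma$ be the deck group. By theorems of Gromov and Varopoulos, the covering is parabolic exactly when $\Gamma$ is a finite extension of $\{0\}$, $\mathbb Z$ or $\mathbb Z^2$. In all other cases the heat kernel of $\Delta$ is $O(t^{-3/2})$ (see \cite{VSC}). If $\Gamma$ is non-amenable, this bound is far from the truth, because $p$ decays at an exponential rate $\lambda_0>0$. The problem is then to estimate $e^{\lambda_0t}p(t,x,x)$.

This problem has mostly been studied for random walks, where the corresponding quantity is $a_n=\rho^{-n}\mu^{*n}(o)$. Here $\mu$ is the step distribution, $\rho$ is its spectral radius and $o$ is the identity. Guivarc'h \cite{Gu} proved that $\sum a_n<\infty$ on every non-amenable group. The exact order $n^{-3/2}$ was found by Lalley \cite{La} for finite range walks on free groups, and by Gou\"ezel and Lalley \cite{GL} and Gou\"ezel \cite{Go} for symmetric finite range walks on hyperbolic groups. Ledrappier and Lim \cite{LL} proved the analogous result for Brownian motion in negative curvature. Larger exponents occur on free products \cite{Ca}. For the simple random walk on a transient transitive graph, the bound $a_n\le Cn^{-3/2}$ is a folklore conjecture recorded by Tang \cite{Ta}. He proved it for graphs with a closed, transitive, amenable and non-unimodular group of automorphisms.

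We prove this bound on all non-amenable groups and coverings, and our main point is that \emph{no symmetry is needed}. Without symmetry there is no spectral theorem, $\lambda_0$ is not the bottom of the $L^2$ spectrum, and $a_n$ need not be monotone. In particular, a bound for the resolvent no longer gives a bound for the heat kernel.

The results are stated in Section \ref{S2}. Section \ref{S3} contains estimates for Markov chains with a group-invariant structure. In Section \ref{S4} we prove the on-diagonal bounds, and in Section \ref{S5} we treat connected sums.

\medskip\noindent\textsc{Notation.} The letters $c,C$ stand for positive constants that may change from line to line. We write $\mathbb N=\{1,2,\dots\}$, and call a number dyadic if it has the form $2^i$ with an integer $i\ge0$.

\section{Statement of main results and examples}\label{S2}

\subsection{Periodic operators}

Let $M$ be a connected normal covering of a closed Riemannian manifold, with deck group $\Gamma$. We call $L=\Delta+b\cdot\nabla+\V$ \emph{periodic} if $b$ and $\V$ are $\Gamma$-invariant. Every invariant second order elliptic operator with smooth real coefficients has this form, up to sign, for a suitable invariant metric. The \emph{generalized principal eigenvalue} of $L$ is
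\[
\lambda_0=\lambda_0(L)=\sup\{\lambda:\ Lh+\lambda h=0\text{ has a positive solution on }M\}.
\]
The supremum is attained, and $t^{-1}\log p(t,x,y)\to-\lambda_0$ as $t\to\infty$ (see \cite{Pi}). For example, a constant drift $b$ in $\mathbb R^n$ has $\lambda_0=|b|^2/4$, although $0$ lies in the $L^2$ spectrum. We call $M$ \emph{parabolic} if its Brownian motion is recurrent.

\subsection{On-diagonal estimates}

\begin{theorem}\label{T1}
Let $M$ be a non-parabolic normal covering of a closed manifold, and let $L$ be a periodic operator on $M$. For any compact set $K\subset M$ there is a constant $C$ such that
\begin{equation}\label{main}
p(t,x,y)\le Ct^{-3/2}e^{-\lambda_0t}\qquad\text{for all }x,y\in K,\ t\ge1.
\end{equation}
In particular, this bound holds for $p(t,x,x)$ uniformly in $x\in M$.
\end{theorem}

A probability measure $\mu$ on a countable group $\Gamma$ is \emph{irreducible} if its support generates $\Gamma$ as a semigroup. Its spectral radius is $\rho=\limsup\mu^{*n}(o)^{1/n}$.

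\begin{theorem}\label{T2}
Let $\Gamma$ be a countable non-amenable group, or a finitely generated group that is not a finite extension of $\{0\}$, $\mathbb Z$ or $\mathbb Z^2$. For every irreducible probability measure $\mu$ on $\Gamma$ there is a constant $C$ such that
\[
\mu^{*n}(o)\le C\rho^nn^{-3/2}\qquad\text{for all }n\ge1.
\]
\end{theorem}

For amenable $\Gamma$, both theorems follow from known arguments, which we recall in Section \ref{Sam}. For non-amenable $\Gamma$ the proof has two parts.

As in \cite{GIS}, we first estimate the derivative of the resolvent with respect to the spectral parameter. We use a differential inequality which, on hyperbolic groups, is one half of a relation obtained in \cite{GL,Go} from Ancona's inequalities. We prove it on every non-amenable group by considering the geometric mean of two Green functions. Such means are a classical source of Hardy inequalities, see \cite{DFP}. This gives the desired bound on average in time.

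In \cite{GIS} one passes from the resolvent to the heat kernel by monotonicity in time. We replace this step by two estimates for the loops of a Markov chain. One bounds the total weight of loops whose length lies in a short interval. The other shows that the loops made by the chain smooth its distribution in time; for loops of length one this idea goes back to Kingman and Orey \cite{KO}. A dyadic decomposition combines the two estimates without any logarithmic loss.

\subsection{Connected sums}

Let $M=M_1\#\cdots\#M_k$ be a connected sum in the sense of \cite{GIS}. Thus there is a connected compact set $K\subset M$, with smooth boundary and non-empty interior, such that the components $E_1,\dots,E_k$ of $M\setminus K$ are isometric to exteriors of compact sets in $M_1,\dots,M_k$. Fix a point $o\in K$.

\begin{theorem}\label{T3}
Let each $M_i$ be a non-parabolic normal covering of a closed manifold, with a periodic operator $L_i$. Let $L=\Delta+b\cdot\nabla+\V$ be an operator on $M$ that coincides with $L_i$ on $E_i$, and set $\lambda=\min_i\lambda_0(L_i)$. Then the heat kernel of $L$ satisfies
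\[
\text{either}\quad\int_1^\infty e^{\lambda t}p(t,o,o)\,dt=\infty,\qquad\text{or}\quad p(t,o,o)\le Ct^{-3/2}e^{-\lambda t}\ \text{ for all }t\ge1.
\]
\end{theorem}

\subsection{Examples}

\begin{example}[Sharpness]
The space $\mathbb H^3$ shows that $3/2$ cannot be increased, even for non-amenable $\Gamma$. On a parabolic covering we have $\lambda_0(\Delta)=0$ and $\int^\infty p\,dt=\infty$, so \eqref{main} fails. The rate $1/(t\log^2t)$ on $\mathbb R^3\#(\mathbb R^2\times\mathbb S^1)$ shows that Theorem \ref{T3} fails if a parabolic summand is allowed. By \cite{Ca}, Theorem \ref{T2} has no matching lower bound in general.
\end{example}

\begin{example}[An infinite connected sum of parabolic manifolds]
Let $M$ be the universal covering of $(\mathbb T^2\times\mathbb S^2)\#(\mathbb T^2\times\mathbb S^2)$. It consists of infinitely many copies of the parabolic manifold $\mathbb R^2\times\mathbb S^2$, glued along a tree. For any finite number of copies, the heat kernel of $\Delta$ decays like $1/t$ by \cite{GIS}. The deck group $\mathbb Z^2*\mathbb Z^2$ of $M$ is non-amenable, so \eqref{main} holds on $M$ for every periodic metric, drift and potential.
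\end{example}

\section{Some auxiliary estimates}\label{S3}

\subsection{Invariant chains}

Let $\Gamma$ be a countable group with identity $o$, let $I$ be a countable set containing $0$, and set $\X=\Gamma\times I$. The group acts on the first factor by left multiplication, and we identify $\Gamma$ with $\Gamma\times\{0\}$. A matrix $D$ on $\X$ is \emph{invariant} if $D(gx,gy)=D(x,y)$ for all $g\in\Gamma$.

Fix a non-negative invariant matrix $Q$ and set $a_n=Q^n(o,o)$. The weight of a path is the product of the entries of $Q$ along it. For $g\in\Gamma$ and $n\in\mathbb N$, let $q(g,n)$ be the total weight of the paths of length $n$ from $o$ to $g$ that avoid $\Gamma$ at times $1,\dots,n-1$. With convolution taken on $\Gamma\times\mathbb Z$, we have
\begin{equation}\label{ren}
Q^n(x,xg)=\sum_{m\ge0}q^{*m}(g,n)\qquad(x,g\in\Gamma).
\end{equation}
We assume that the following conditions hold with some $c_0\in(0,1)$.

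\begin{itemize}
\item[$(a)$] There is a positive function $h$ on $\X$ such that $Qh=h$, and the stochastic matrix $P(x,y)=Q(x,y)h(y)/h(x)$ satisfies $P(x,\Gamma)\ge c_0$ for all $x\in\X$.
\item[$(b)$] Any two points of $\Gamma$ are joined by a path of positive weight. There is a finite set $S=S^{-1}\subset\Gamma$ that contains $o$ and generates a non-amenable subgroup, such that $Q(o,s)\ge c_0$ for all $s\in S$.
\end{itemize}

Let $(X_n)$ be the chain with transition matrix $P$. Then $a_n=P^n(o,o)\le1$. By $(a)$, the number $N_n$ of visits of $X_0,\dots,X_n$ to $\Gamma$ dominates a binomial variable, so
\begin{equation}\label{visits}
\PP_x\big(N_n<c_0(n+1)/2\big)\le Ce^{-cn}.
\end{equation}
For a matrix $D$ set
\[
\|D\|=\sup_x\sum_y|D(x,y)|\,h(y)/h(x).
\]
If $f$ is a polynomial, then $\|f(Q)\|$ is the norm of $f(P)$ on $\ell^\infty(\X)$.

Let $\N$ be the set of measures $\nu$ on $\Gamma\times\mathbb N$ of total mass at most $1$ such that $\nu(s,1)\ge c_0^2/4$ for all $s\in S$. Denote by $\|\cdot\|_{2\to2}$ the norm of a convolution operator on $\ell^2(\Gamma)$. By Kesten's theorem \cite{Ke}, $\|1_S\|_{2\to2}<|S|$. Hence every $\nu\in\N$ satisfies
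\begin{equation}\label{gap}
\sum_n\|\nu(\cdot,n)\|_{2\to2}\le r:=1-\frac{c_0^2}4\big(|S|-\|1_S\|_{2\to2}\big)<1.
\end{equation}
For $x\in\Gamma$, the measure $\nu^x(g,n)=q(g,n)h(xg)/h(x)$ belongs to $\N$, because $h(xs)\ge Q(xs,x)h(x)\ge c_0h(x)$. Our last condition is the following.

\begin{itemize}
\item[$(c)$] There are $m,n_0\in\mathbb N$ and $\varepsilon_0>0$ such that $\sum_{n\le n_0}q^{*m}(o,n)\ge r^m+\varepsilon_0$.
\end{itemize}

\begin{theorem}\label{T4}
Under $(a)$ and $(b)$ we have $a_n\le Cn^{-3/2}$ for all $n\ge1$. If $(c)$ also holds, then $C$ depends only on $c_0,|S|,r,m,n_0,\varepsilon_0$.
\end{theorem}

If $(c)$ fails, then $\sum_nq^{*m}(o,n)\le r^m$ for all $m$, and $a_n$ decays exponentially by \eqref{ren} and \eqref{visits}. We therefore assume $(a)$--$(c)$ until the end of Section \ref{Ssum}. All constants there depend only on the listed parameters. Fix an integer $W_0\ge2$ such that
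\[
e^{-n_0/W_0}(r^m+\varepsilon_0)\ge r^m+\varepsilon_0/2.
\]

\subsection{Bridges}

Let $W\ge W_0$, and let $\phi$ be one of the functions $e^{i/W}$ and $e^{-|i|/W}$ of $i\in\mathbb Z$. For $t\in\mathbb Z$ define
\[
F_t=\sum_{j\ge0}\phi(t-j)Q^j.
\]
The entries are finite because $Q^j(x,y)\le h(x)/h(y)$. Clearly,
\begin{equation}\label{Fprop}
F_t\ge QF_{t-1},\qquad F_{t'}\ge e^{-|t-t'|/W}F_t.
\end{equation}
Whenever $F_t(o,y)>0$, set
\[
\nu_{t,y}(g,n)=q(g,n)\,F_{t-n}(g,y)/F_t(o,y).
\]
This measure has mass at most $1$. It is the law of the first excursion of a path conditioned to end at $y$. For two measures of mass at most $1$, put
\[
\Hl(\nu,\nu')=1-\sum\sqrt{\nu\nu'}\in[0,1].
\]
The Cauchy--Schwarz inequality gives $\sum|\nu-\nu'|\le3\sqrt{\Hl(\nu,\nu')}$.

Let $D$ be a non-negative invariant matrix with $\|D\|<\infty$, and let $u\in\mathbb Z$. Define a measure on the pairs $(k,y)$, where $k\ge0$ and $y\in\X$, by
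\[
\beta_u(k,y)=F_{u-k}(o,y)\,(DQ^k)(y,o).
\]
Its total mass is
\begin{equation}\label{mass}
|\beta_u|=\sum_{j,k\ge0}\phi(u-j-k)\,(Q^jDQ^k)(o,o)<\infty.
\end{equation}

The next lemma says that the first excursion of a closed path depends substantially on the point $y$ through which the path passes. It is the only place where non-amenability is used.

\begin{lemma}\label{Ldisc}
For any sequence $\nu_0,\nu_1,\dots$ in $\N$,
\[
\sum_{k,y}\beta_u(k,y)\,\Hl(\nu_{u-k,y},\nu_k)\ge c\,|\beta_u|.
\]
\end{lemma}

\begin{proof}
Assume that $|\beta_u|>0$, and choose $(k_0,y_0)$ with law $\beta=\beta_u/|\beta_u|$. Given $(k_{i-1},y_{i-1})$, choose $(g_i,l_i)$ according to $\nu_{u-k_{i-1},y_{i-1}}$, and set
\[
k_i=k_{i-1}+l_i,\qquad y_i=g_i^{-1}y_{i-1}.
\]
The process is killed with the remaining probability. By invariance, the mass that one step carries from $\beta_u$ to a pair $(k,y)$ equals
\[
F_{u-k}(o,y)\sum_{g\in\Gamma,\ l\le k}(DQ^{k-l})(y,g^{-1})\,q(g,l).
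\]
Decomposing a path from $y$ to $o$ at its last visit to $\Gamma$ before the final time, we see that the sum is at most $(DQ^k)(y,o)$. Hence the law of each $(k_i,y_i)$ is dominated by $\beta$.

Let $\mathcal E$ be the event that the process survives $m$ steps and $g_1\cdots g_m=o$. Given $(k_0,y_0)$, its probability is
\[
\sum_nq^{*m}(o,n)\,\frac{F_{u-k_0-n}(o,y_0)}{F_{u-k_0}(o,y_0)}\ge r^m+\varepsilon_0/2,
\]
by $(c)$ and \eqref{Fprop}. Now replace the transition weights $\nu_{u-k,y}$ by $\min(\nu_{u-k,y},\nu_k)$. By the domination just proved, the probability of $\mathcal E$ decreases by at most
\[
m\,\EE_\beta\sum|\nu_{u-k,y}-\nu_k|\le3m\big(\EE_\beta\,\Hl(\nu_{u-k,y},\nu_k)\big)^{1/2}.
\]
Given $k_0$, the new probability is at most
\[
\sum_{l_1,\dots,l_m}\big(\nu_{k_0}(\cdot,l_1)*\cdots*\nu_{k_{m-1}}(\cdot,l_m)\big)(o)\le r^m.
\]
Here we bounded each term by the product of the operator norms, and applied \eqref{gap} to the sums over $l_m,\dots,l_1$ in this order. It follows that $\EE_\beta\Hl\ge(\varepsilon_0/6m)^2$.
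\end{proof}

\subsection{The resolvent and its derivative}

Set
\[
G=\sum_{n\ge0}a_n,\qquad\eta(W)=\sum_{0\le n\le W}(n+1)a_n.
\]

\begin{lemma}\label{Lres}
We have $G\le C$, and $\eta(W)\le C\sqrt W$ for all $W\ge1$.
\end{lemma}

\begin{proof}
Let $W\ge W_0$ be real, and put $z=e^{-1/W}>1/2$ and $G_z=\sum_jz^jQ^j$. In this proof all points lie in $\Gamma$. On $\Gamma$, the kernel $G_z$ is positive, and it is the Green function of the walk with step weights $q_z(g)=\sum_nq(g,n)z^n$. Define
\[
\sigma=\sum_{y\in\Gamma}G_z(o,y)G_z(y,o),\qquad\pi(y)=G_z(o,y)G_z(y,o)/\sigma.
\]
For $\phi(i)=e^{i/W}$ we have $F_t=z^{-t}G_z$, so $\nu_{t,y}=:\nu_y$ does not depend on $t$. Since $G_z(s,y)\ge zc_0G_z(o,y)$ for $s\in S$, we have $\nu_y\in\N$.

Apply Lemma \ref{Ldisc} with $u=0$, with $D$ the diagonal matrix $1_\Gamma$, and with all $\nu_k$ equal to $\nu_{y_3}$. Averaging over $y_3$, we obtain
\begin{equation}\label{two}
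\sum_{y_2,y_3}\pi(y_2)\pi(y_3)\,\Hl(\nu_{y_2},\nu_{y_3})\ge c.
\end{equation}

Fix $y_2,y_3$, and put
\[
w(x)=\sqrt{G_z(x,y_2)G_z(x,y_3)},\qquad\Hl_x=\Hl(\nu_{x^{-1}y_2},\nu_{x^{-1}y_3}).
\]
By the definition of $\Hl$ we have $w(x)=\Hl_xw(x)+\sum_gq_z(g)w(xg)$. Iteration gives, for every $y_1$,
\begin{equation}\label{riesz}
w(y_1)\ge\sum_xG_z(y_1,x)\,\Hl_x\,w(x).
\end{equation}
Taking $y_1=o$ and keeping only the term $x=o$, we get $G_z(o,o)\Hl(\nu_{y_2},\nu_{y_3})\le1$. By \eqref{two}, $G_z(o,o)\le C$, and letting $z\to1$ proves that $G\le C$.

Next, let $\chi=\chi(x;y_1,y_2,y_3)$ be the indicator of the inequality
\[
\frac{G_z(x,y_3)}{G_z(x,y_2)}\ge\frac{G_z(y_1,y_3)}{G_z(y_1,y_2)}.
\]
If $\chi=1$, then $w(x)/w(y_1)\ge G_z(x,y_2)/G_z(y_1,y_2)$. Hence \eqref{riesz} implies
\[
G_z(y_1,y_2)\ge\sum_xG_z(y_1,x)G_z(x,y_2)\,\Hl_x\,\chi.
\]
Decomposing paths at their first visit to $x$, we also have
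\[
G_z(y,y')\ge G^{-1}G_z(y,x)G_z(x,y').
\]
Use the last inequality for the pairs $(y_2,y_3)$ and $(y_3,y_1)$, take $y_1=o$, and sum over $y_2,y_3$. After translating all points by $x^{-1}$, we obtain
\[
(G_z^3)(o,o)\ge\frac{\sigma^3}{G^2}\sum_{y_1,y_2,y_3}\pi(y_1)\pi(y_2)\pi(y_3)\,\Hl(\nu_{y_2},\nu_{y_3})\,\chi(o;y_1,y_2,y_3).
\]
Exchanging $y_2$ and $y_3$ preserves $\Hl$ and reverses the inequality that defines $\chi$. So the last sum is at least half of the sum in \eqref{two}, and
\[
(G_z^3)(o,o)\ge c\sigma^3.
\]

Let $\gamma(z)=\sum_n(n+1)a_nz^n$, which is the derivative of $zG_z(o,o)$. Then
\[
(G_z^3)(o,o)=\gamma+\tfrac z2\gamma',\qquad\sigma=\sum_nz^n\,\EE_o[N_n;X_n=o]\ge1.
\]
By \eqref{visits}, $\gamma\le C\sigma$. Therefore $\gamma+\gamma'\ge c\gamma^3$ on $[e^{-1/W_0},1)$. If $\gamma(z)^2\ge2/c$, then $\gamma'\ge c\gamma^3/2$ on $[z,1)$, and integration gives $\gamma(z)^{-2}\ge c(1-z)$. In either case $\gamma(z)\le C(1-z)^{-1/2}$. It remains to note that $\eta(W)\le e\,\gamma(e^{-1/W})$.
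\end{proof}

\subsection{Loops}

From now on $\phi(i)=e^{-|i|/W}$. Let $W\ge W_0$ and $n\ge0$ be integers, and set
\[
J=\{n,\dots,n+W-1\},\qquad T=n+W.
\]
Let $D$ be a non-negative invariant matrix with $\|D\|<\infty$, and let $x_0\in\X$. Define a measure $\M$ on the sequences $(\tau;X_0,\dots,X_\tau;Y_0,Y_1,\dots)$ as follows.
\begin{itemize}
\item An integer $\tau\ge0$ has weight $\phi(T-\tau)$.
\item $X_0,\dots,X_\tau$ is the chain $P$ started at $x_0$.
\item The step from $X_\tau=y$ to $Y_0=y'$ has weight $D(y,y')h(y')/h(y)$.
\item From $Y_0$ on, $Y$ is again the chain $P$.
\end{itemize}
The total mass of $\M$ is at most $3W\|D\|$. Let $\mathcal L$ be the event that $X_s=Y_k$ for some $0\le s\le\tau$ and $k\ge0$ with $T-s+k\in J$. Note that the last condition forces $s>k$.

\begin{lemma}\label{Lloop}
We have
\[
\M(\mathcal L)\ge\frac{cW}{\eta(W)}\sum_{j+k\in J}(Q^jDQ^k)(o,o).
\]
\end{lemma}

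\begin{proof}
Set $B=\sum_{u\in J}|\beta_u|$. By \eqref{mass}, $B\ge e^{-1}W\sum_{j+k\in J}(Q^jDQ^k)(o,o)$. So it suffices to prove that $\M(\mathcal L)\ge cB/\eta(W)$.

For $x\in\Gamma$, put $\Hl_t(x,y)=\Hl(\nu_{t,x^{-1}y},\nu^x)$ if $F_t(x,y)>0$, and $\Hl_t(x,y)=0$ otherwise. Consider
\[
Z=\sum_{s,k}1\{s\le\tau,\ X_s=Y_k\in\Gamma,\ T-s+k\in J\}\;\Hl_{T-s}(X_s,X_\tau).
\]
We shall prove that
\begin{equation}\label{moments}
\int Z\,d\M\ge cB,\qquad\int Z^2\,d\M\le C\eta(W)B.
\end{equation}
Since $Z$ vanishes outside $\mathcal L$, the lemma then follows from the Cauchy--Schwarz inequality.

\emph{First moment.} Write $u=T-s+k$. The factors $h$ cancel along a closed path, so
\[
\int Z\,d\M=\sum_{u\in J}\sum_{k\ge0}\sum_{x\in\Gamma}P^{T-u+k}(x_0,x)\sum_y\beta_u(k,y)\,\Hl(\nu_{u-k,y},\nu^x).
\]
As $T-u+k\ge1$, condition $(a)$ gives $P^{T-u+k}(x_0,\Gamma)\ge c_0$. For each $u$ and $k$, choose $x$ for which the innermost sum does not exceed its weighted average over $x$. Lemma \ref{Ldisc}, applied for each $u$ to the resulting measures $\nu^x$, gives the first bound in \eqref{moments}.

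\emph{Second moment.} It suffices to consider pairs of terms $(s,k)$ and $(s',k')$ with $s\le s'$. Write
\[
x=X_s,\quad x'=X_{s'},\quad i=s'-s,\quad u=T-s+k,\quad u'=T-s'+k'.
\]

Suppose first that $k'\le k$, so that the two loops are nested. Then $i'=k-k'$ satisfies $i+i'=u-u'<W$. Using $\Hl\le1$, we bound the contribution of these pairs by
\[
\sum_{u'\in J}\sum_{k'}\sum_{i+i'<W}\sum_{x,x'\in\Gamma}P^s(x_0,x)\,Q^i(x,x')\Big(\sum_y\beta_{u'}(k',y)\Big)Q^{i'}(x',x)\le B\,\eta(W).
\]

Suppose now that $k'>k$, so that the loops cross. Then $i'=k'-k$ satisfies $|i'-i|=|u'-u|<W$. With $t=T-s=u-k$, the contribution of these pairs is at most
\begin{equation}\label{cross}
\sum_{u\in J}\sum_k\sum_{x\in\Gamma}\sum_yP^s(x_0,x)\,(DQ^k)(y,x)\,\Sigma(t,x,y),
\end{equation}
where
\[
\Sigma(t,x,y)=\sum_{i\ge0}\sum_{x'\in\Gamma}Q^i(x,x')\,F_{t-i}(x',y)\,\Hl_{t-i}(x',y)\,\Pi_i(x,x')
\]
and
\[
\Pi_i(x,x')=\sum_{i'\ge0,\ |i'-i|<W}P^{i'}(x,x').
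\]
We estimate $\Pi_i$ in two ways. Let $f_j$ be the total weight of the paths of length $j$ from $x$ for which $j$ is the first time in the range $|j-i|<W$ at which the path is at $x'$. Then
\[
\Pi_i(x,x')\le G\,\frac{h(x')}{h(x)}\sum_jf_j.
\]
Since $Qh=h$ and $F_t\ge QF_{t-1}$, optional stopping gives
\[
\sum_jf_j\,h(x')\le h(x),\qquad\sum_jf_j\,F_{t-j}(x',y)\le F_t(x,y).
\]
Moreover, $F_{t-j}\ge e^{-1}F_{t-i}$ by \eqref{Fprop}. The geometric mean of the two resulting bounds is
\[
\Pi_i(x,x')\le2G\left(\frac{F_t(x,y)\,h(x')}{F_{t-i}(x',y)\,h(x)}\right)^{1/2}.
\]
The function $w(t,x)=\sqrt{F_t(x,y)h(x)}$ satisfies
\[
w(t,x)=\Hl_t(x,y)\,w(t,x)+\sum_{g,l}q(g,l)\,w(t-l,xg).
\]
Iterating this identity and using \eqref{ren}, we get
\[
\sum_{i\ge0}\sum_{x'\in\Gamma}Q^i(x,x')\,\Hl_{t-i}(x',y)\,w(t-i,x')\le w(t,x).
\]
Consequently $\Sigma(t,x,y)\le2G\,F_t(x,y)$, and \eqref{cross} is at most $2GB$. Since $G\le C$ and $\eta\ge1$, this proves \eqref{moments}.
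\end{proof}

\begin{corollary}\label{Cwin}
Let $W\in\mathbb N$, and let $J$ be a set of $W$ consecutive non-negative integers. For any real polynomial $f$,
\begin{equation}\label{window}
\sum_{\ell\in J}(\ell+1)\,\big|(Q^\ell f(Q))(o,o)\big|\le C\eta(W)\,\|f(Q)\|.
\end{equation}
In particular, for all integers $1\le V\le W$,
\begin{equation}\label{sub}
\eta(W)/W\le C\,\eta(V)/V.
\end{equation}
\end{corollary}

\begin{proof}
We may assume that $W\ge W_0$, because $1\le\eta(W)\le C$ for $W\le W_0$. Let $D(x,y)=|f(Q)(x,y)|$. For each of the $\ell+1$ pairs $j,k\ge0$ with $j+k=\ell$, we have
\[
|(Q^\ell f(Q))(o,o)|=|(Q^jf(Q)Q^k)(o,o)|\le(Q^jDQ^k)(o,o).
\]
So \eqref{window} follows from Lemma \ref{Lloop} and the bound $\M(\mathcal L)\le3W\|D\|$. To obtain \eqref{sub}, take $f=1$ and cover $\{0,\dots,W\}$ by at most $2W/V$ intervals of $V$ integers.
\end{proof}

For $V\in\mathbb N$, let $\kappa(V)$ be the largest $k\in\mathbb N$ such that $\eta(2k)\le\eta(V)/2$, and let $\kappa(V)=1$ if there is no such $k$. By Lemma \ref{Lres},
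\begin{equation}\label{kappa}
c\,\eta(V)^2\le\kappa(V)\le V.
\end{equation}
A \emph{loop} of the chain is an interval $[s,s']$ with $s<s'$ and $X_s=X_{s'}$. We say that it \emph{covers} the times $s,\dots,s'-1$.

\begin{corollary}\label{Ccover}
For every $V\in\mathbb N$ there is an integer $N\le CV$ with the following property. For any starting point, the expected number of times covered by loops $[s,s']\subset[0,N]$ with
\begin{equation}\label{length}
c\,\kappa(V)\le s'-s\le1+C(V-1)
\end{equation}
is at least $cN$.
\end{corollary}

\begin{proof}
If $V<W_0$, take $N=2$. By $(a)$ and $(b)$, the interval $[1,2]$ is a loop with probability at least $c_0^2$.

Let $V\ge W_0$ and $\kappa=\kappa(V)$. We claim that
\[
\sum_{\kappa\le\ell\le V}(\ell-\kappa+1)a_\ell\ge c\,\eta(V).
\]
If $\eta(2\kappa)\le\eta(V)/2$, the terms with $\ell>2\kappa$ contribute at least $\eta(V)/4$. Otherwise $\kappa=1$, and the claim follows from $a_1\ge c_0$.

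Apply Lemma \ref{Lloop} with $W=V$, $n=0$ and $D=Q^\kappa$. In this case we can take $Y_k=X_{\tau+\kappa+k}$ for a single chain $X$, and we obtain
\[
\sum_{\tau\ge0}e^{-|V-\tau|/V}\,\PP_{x_0}(\mathcal L_\tau)\ge cV.
\]
Here $\mathcal L_\tau$ is the event that $X_s=X_{\tau+\kappa+k}$ for some $0\le k<s\le\tau$. If $R$ is a large enough integer constant, the terms with $\tau\ge RV$ contribute less than $cV/2$. For $\tau<RV$, the event $\mathcal L_\tau$ implies that $\tau$ is covered by a loop of length at least $\kappa$ contained in $[0,(2R+1)V]$. So we can take $N=(2R+1)V$.
\end{proof}

\section{On-diagonal estimates}\label{S4}

\subsection{Smoothing in time}

For $W,t\in\mathbb N$ put
\[
A_W(\zeta)=\frac1W\sum_{j=0}^{W-1}\zeta^j,\qquad\delta(W,t)=W\,\big\|Q^t(1-Q)A_W(Q)^2\big\|.
\]
Since $W(1-\zeta)A_W(\zeta)=1-\zeta^W$, we always have $\delta(W,t)\le2$.

\begin{lemma}\label{Lsmooth}
For all integers $1\le V\le W$ and $t\ge1$,
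\[
\delta(W,t)\le C\left(\frac{V-1}W+\frac W{\sqrt{t\,\kappa(V)}}\right).
\]
\end{lemma}

\begin{proof}
Let $N$ be as in Corollary \ref{Ccover}, and write $\kappa=\kappa(V)$. Then $N\kappa\le CW^2$. If $t<N$, the claim follows from $\delta\le2$, so assume that $t\ge N$.

Fix a starting point and a real function $\psi$ on $\X$ with $|\psi|\le1$. For $0\le s\le t$ set
\[
v_s=P^{t-s}A_W(P)^2\psi,\qquad\xi_s=v_s(X_s),\qquad\xi'_s=((1-P)v_s)(X_s).
\]
Both $\xi$ and $\xi'$ are martingales, with $|\xi|\le1$ and $|\xi'|\le2/W$. We have to estimate $W|\xi'_0|$.

On a loop $[s,s']$ of length $\ell$ we have
\[
\xi_{s'}-\xi_s=\sum_{j<\ell}\big(P^j(1-P)v_{s'}\big)(X_{s'}).
\]
Since $|(1-P)^2v_{s'}|\le4/W^2$, it follows that
\begin{equation}\label{taylor}
|\xi_{s'}-\xi_s-\ell\,\xi'_{s'}|\le2\ell(\ell-1)/W^2.
\end{equation}

By orthogonality of martingale increments, there is an interval $[\theta,\theta+N]\subset[0,t]$ such that
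\begin{equation}\label{block}
\EE(\xi_{\theta+N}-\xi_\theta)^2+W^2\,\EE(\xi'_{\theta+N}-\xi'_\theta)^2\le10N/t.
\end{equation}
Condition on $X_\theta$. Let $\alpha=|\xi'_\theta|$, and let $\mathsf v$ and $\mathsf v'$ be the conditional variances of $\xi_{\theta+N}$ and $\xi'_{\theta+N}$. We claim that
\begin{equation}\label{alpha}
\alpha\le C\left(\frac{V-1}{W^2}+\sqrt{\mathsf v'}+\sqrt{\frac{\mathsf v}{\kappa N}}\right).
\end{equation}
To prove this, we may assume that $\alpha>C_1\big((V-1)/W^2+\sqrt{\mathsf v'}\big)$ with a large constant $C_1$.

Call an interval $[s,s']\subset[\theta,\theta+N]$ \emph{steep} if it satisfies \eqref{length} and
\[
|\xi_{s'}-\xi_s|\ge\alpha(s'-s)/4.
\]
By Kolmogorov's inequality, $|\xi'|\ge\alpha/2$ on the whole of $[\theta,\theta+N]$, except with probability at most $4/C_1^2$. When this holds, \eqref{taylor} shows that every loop in $[\theta,\theta+N]$ satisfying \eqref{length} is steep. By Corollary \ref{Ccover}, the expected number of times covered by steep intervals is therefore at least $cN$.

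On the other hand, a steep interval with length in $[2^i,2^{i+1})$ is contained in one of the windows
\[
[\theta+j2^{i+1},\,\theta+(j+2)2^{i+1}]\cap[\theta,\theta+N],\qquad j\ge0,
\]
and the oscillation of $\xi$ on that window is at least $\alpha2^i/4$. The expected squared increments of $\xi$ over these windows add up to at most $2\mathsf v$. By Kolmogorov's inequality, the expected number of windows with such an oscillation is at most $C\mathsf v/(\alpha^24^i)$. Each window covers at most $2^{i+2}$ times, and only the indices with $2^{i+1}>c\kappa$ occur. Summing over $i$, we obtain $cN\le C\mathsf v/(\alpha^2\kappa)$, which proves \eqref{alpha}.

Finally, $|\xi'_0|\le\EE\alpha$. By \eqref{block} and \eqref{alpha},
\[
W|\xi'_0|\le C\left(\frac{V-1}W+\sqrt{\frac Nt}+\frac W{\sqrt{\kappa t}}\right).
\]
The middle term is at most a constant times the last one, because $N\kappa\le CW^2$.
\end{proof}

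\subsection{Proof of Theorem \ref{T4}}\label{Ssum}

We may assume that $n\ge10$. Put $t=\lfloor n/10\rfloor$ and $\omega(W)=W/\eta(W)$. Below, $V$ and $W$ range over dyadic numbers. Let $W_*$ be the smallest $W$ with $\omega(W)\ge\sqrt n$. By Lemma \ref{Lres}, $\omega(W)\ge c\sqrt W$. Hence $W_*$ exists, $W_*\le Cn$, and $\eta(W_*)\le C\sqrt n$.

\emph{Step 1: decomposition.} Let $\mathcal B$ denote any polynomial whose coefficients have absolute sum bounded by an absolute constant, so that $\|\mathcal B(Q)\|\le C$. Define
\[
\Phi_W=1-(1-A_W^{11})^5.
\]
Then $\Phi_1=1$ and $\Phi_W=A_W\mathcal B$. Both $1-A_W^{11}$ and $1-A_{2W}^{11}$ have the form $W(1-\zeta)\mathcal B$. Since $A_{2W}=A_W(1+\zeta^W)/2$, their difference has the form $A_W^{11}W(1-\zeta)\mathcal B$. Factoring the difference of fifth powers, we obtain
\[
\Phi_W-\Phi_{2W}=A_W\big[W(1-\zeta)A_W^2\big]^5\mathcal B.
\]
Therefore
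\[
\zeta^n(\Phi_W-\Phi_{2W})=\zeta^{n-5t}A_Wf,\qquad\text{where }\|f(Q)\|\le C\delta(W,t)^5.
\]
Now write
\[
\zeta^n=\zeta^n\Phi_{W_*}+\sum_{W<W_*}\zeta^n(\Phi_W-\Phi_{2W}),
\]
substitute $Q$ for $\zeta$, and apply \eqref{window} to each term. Since $n-5t\ge n/2$ and $\omega(W_*)\ge\sqrt n$, we get
\begin{equation}\label{LP}
a_n\le Cn^{-3/2}+\frac Cn\sum_{W<W_*}\frac{\eta(W)}W\,\delta(W,t)^5.
\end{equation}

\emph{Step 2: choice of the loop scale.} Given $W$, let $V\le W$ be the largest dyadic number such that
\[
\frac{V-1}W\le\frac W{\sqrt{t\,\kappa(V)}}.
\]
It exists because $V=1$ satisfies this inequality. Lemma \ref{Lsmooth} gives $\delta(W,t)\le CW/\sqrt{n\kappa(V)}$. We also have $\delta(W,t)\le CV/W$: this follows from Lemma \ref{Lsmooth} applied to $2V$ if $V<W$, and from $\delta\le2$ if $V=W$. Using the first bound twice, the second three times, and \eqref{sub}, we obtain
\[
\frac{\eta(W)}W\,\delta(W,t)^5\le\frac Cn\cdot\frac VW\cdot\frac{V\eta(V)}{\kappa(V)}.
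\]
For fixed $V$, the sum of $V/W$ over $W\ge V$ equals $2$. By \eqref{LP}, it remains to prove that
\begin{equation}\label{last}
\sum_{V<W_*}\frac{V\eta(V)}{\kappa(V)}\le C\sqrt n.
\end{equation}

\emph{Step 3: summation.} Let $\bar\omega(V)=\max_{V'\le V}\omega(V')$. By \eqref{sub}, $\bar\omega\le C_2\omega$ for a constant $C_2\ge1$. Fix a dyadic constant $\Lambda\ge4C_2$. The terms of \eqref{last} with $V\le\Lambda$ have a bounded sum. For $V>\Lambda$ there are two cases.

If $\eta(V/\Lambda)\le\eta(V)/2$, then $\kappa(V)\ge V/(2\Lambda)$. Hence
\[
\frac{V\eta(V)}{\kappa(V)}\le2\Lambda\,\eta(V)\le4\Lambda\big(\eta(V)-\eta(V/\Lambda)\big).
\]
By telescoping, these terms add up to at most $C\eta(W_*)\le C\sqrt n$.

If $\eta(V/\Lambda)>\eta(V)/2$, then $\omega(V)>\frac\Lambda2\,\omega(V/\Lambda)\ge2\bar\omega(V/\Lambda)$. By \eqref{kappa},
\[
\frac{V\eta(V)}{\kappa(V)}\le C\omega(V)\le2C\big(\bar\omega(V)-\bar\omega(V/\Lambda)\big).
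\]
These terms add up to at most $C\max_{V<W_*}\omega(V)\le C\sqrt n$. This proves \eqref{last} and Theorem \ref{T4}.\qed

\subsection{Proof of Theorem \ref{T1}: non-amenable case}

We construct an invariant chain by Nummelin's splitting method \cite{Nu}. Let $h_0>0$ solve $Lh_0+\lambda_0h_0=0$. By periodicity and local elliptic estimates, $\nabla\log h_0$ is bounded. The diffusion generated by $\Delta+(b+2\nabla\log h_0)\cdot\nabla$ has bounded drift on a manifold of bounded geometry, so it does not explode. Hence the integral operator $H$ with kernel $e^{\lambda_0}p(1,x,y)$ satisfies $Hh_0=h_0$.

Choose a precompact open set $U$ whose translates cover $M$. The finite symmetric set
\[
S=\{s\in\Gamma:U\cap sU\ne\emptyset\}
\]
generates $\Gamma$, since $M$ is connected. Write $\varphi_g=1_{gU}$. The function $\sum_g\varphi_g(x)\varphi_g(y)$ is bounded and vanishes when $d(x,y)>\operatorname{diam}U$. So, for small $\varepsilon>0$, the operator
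\[
R=H-\varepsilon\sum_g\varphi_g\otimes\varphi_g
\]
has a positive kernel. Denote by $\langle\cdot,\cdot\rangle$ the integral of a product over $M$, and set
\[
q(g,n)=\varepsilon\langle\varphi_o,R^{n-1}\varphi_g\rangle.
\]
On $\X=\Gamma\times\{0,1,2,\dots\}$ define
\[
Q\big((g,i),(g,i+1)\big)=1,\qquad Q\big((g,i),(g',0)\big)=q(g^{-1}g',i+1),
\]
and let all other entries be zero. The excursion weights of $Q$ are the numbers $q(g,n)$. Put $h(g,i)=\langle\varphi_g,R^ih_0\rangle$. Then
\[
Qh(g,i)=\langle\varphi_g,R^{i+1}h_0\rangle+\varepsilon\sum_{g'}\langle\varphi_g,R^i\varphi_{g'}\rangle\langle\varphi_{g'},h_0\rangle=\langle\varphi_g,R^iHh_0\rangle=h(g,i).
\]
Since $\nabla\log h_0$ is bounded, we have $\sum_{g'}\langle\varphi_{g'},h_0\rangle\varphi_{g'}\ge ch_0$. Thus the sum over $g'$ in the last display is at least $c\,h(g,i)$, which proves $(a)$. Condition $(b)$ holds because $Q(o,s)=\varepsilon\operatorname{vol}(U\cap sU)>0$ for $s\in S$.

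Expanding $H^n=(R+\varepsilon\sum_g\varphi_g\otimes\varphi_g)^n$ and using \eqref{ren}, we find that
\[
a_{n+1}=\varepsilon\langle\varphi_o,H^n\varphi_o\rangle=\varepsilon e^{\lambda_0n}\int_U\int_Up(n,x,y)\,dx\,dy\qquad(n\ge1).
\]
By Theorem \ref{T4}, this is at most $Cn^{-3/2}$. The local parabolic Harnack inequality, applied to $L$ in $x$ and to its adjoint in $y$, now gives \eqref{main}.\qed

\subsection{Proof of Theorem \ref{T2}: non-amenable case}\label{Sgr}

Let $d$ be the period of the walk. The elements reached at times divisible by $d$ form a subgroup $\Gamma_0$ of index $d$, on which $\mu^{*d}$ is irreducible and aperiodic. Choose a finite symmetric set $S\subset\Gamma_0$ that contains $o$ and generates a non-amenable subgroup. For large $j$, the measure $\mu^{*jd}$ is positive on $S$ and irreducible on $\Gamma_0$, and its spectral radius is $\rho^{jd}$. Since $\mu^{*n}(o)\mu^{*i}(o)\le\mu^{*(n+i)}(o)$, it suffices to prove the theorem for $\mu^{*jd}$. So we may assume that $\mu\ge c_0$ on $S$.

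Exhaust the support of $\mu$ by increasing finite sets $T_l\supset S$, each of which generates as a semigroup a subgroup $\Gamma_l$. This is possible: for each $g$ in a given finite set, add the letters of a word in the support that represents $g^{-1}$. Let $\mu_l=\mu1_{T_l}$. By supermultiplicativity, its spectral radius is $\rho_l=\sup_n\mu_l^{*n}(o)^{1/n}$, so $\rho_l\uparrow\rho$.

Set $\X=\Gamma_l$ and $Q(x,y)=\mu_l(x^{-1}y)/\rho_l$. An irreducible walk of finite range on an infinite set has a positive harmonic function at its spectral radius (see \cite[Section 7]{Wo}). Hence $(a)$ and $(b)$ hold, with $c_0$ and $r$ independent of $l$. Since $r<1$, there is $m$ such that $\rho^{-m}\mu^{*m}(o)>r^m$. Then $(c)$ holds for all large $l$, with $n_0=m$ and a fixed $\varepsilon_0$. By Theorem \ref{T4},
\[
\mu_l^{*n}(o)\le C\rho_l^nn^{-3/2}
\]
with $C$ independent of $l$. It remains to let $l\to\infty$.\qed

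\subsection{The amenable case}\label{Sam}

The following averaging argument is known; compare \cite{LP}. Let $\Gamma$ be amenable, with a right-invariant mean $\mathfrak m$. Under the hypotheses of Theorem \ref{T1} or \ref{T2}, $\Gamma$ is finitely generated and has at least cubic growth, by Gromov's theorem.

In Theorem \ref{T2} we may assume, as in Section \ref{Sgr}, that $\mu$ is positive on a symmetric generating set containing $o$. There is $h>0$ such that $\sum_s\mu(s)h(xs)\le\rho h(x)$ for all $x$ (see \cite[Section 7]{Wo}). For each $s$, the function $x\mapsto\log(h(xs)/h(x))$ is bounded. Define $\log\chi(s)$ to be its mean. Then $\chi$ is multiplicative, and $\rho':=\sum_s\mu(s)\chi(s)\le\rho$ by Jensen's inequality. Varopoulos's bound $\nu^{*n}(o)\le Cn^{-3/2}$ holds for every probability measure $\nu$ that is positive on such a generating set, symmetric or not \cite[Chapter VII]{VSC}. Applying it to $\nu=\mu\chi/\rho'$ proves the theorem.

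In Theorem \ref{T1}, fix $x_0\in M$ and put $w_g(x)=\log h_0(gx)-\log h_0(gx_0)$. These functions and all their derivatives are locally bounded, uniformly in $g$, and
\[
\Delta w_g+|\nabla w_g|^2+b\cdot\nabla w_g+\V+\lambda_0=0.
\]
Let $w=\mathfrak m_g(w_g)$. Then $\nabla w$ is $\Gamma$-invariant, and by convexity $w$ satisfies the last relation with $\le$ in place of $=$. Hence
\[
e^{-w}(L+\lambda_0)e^w=\Delta+b'\cdot\nabla+\V'
\]
is periodic, with $\V'\le0$. It suffices to bound the heat kernel of $\Delta+b'\cdot\nabla$. On the closed base, this operator has a smooth positive invariant density. With respect to that density, it is the sum of a weighted Laplacian and a divergence-free drift. Such a drift does not affect Nash's argument. The Nash inequality on $M$ that yields Varopoulos's bound \cite{VSC} therefore gives the estimate $Ct^{-3/2}$ for $t\ge1$.\qed

\section{Estimates on connected sums}\label{S5}

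\begin{proof}[Proof of Theorem \ref{T3}]
Assume that $\int_1^\infty e^{\lambda t}p(t,o,o)\,dt<\infty$. Then $L+\lambda$ has a positive Green function, and hence $Lh+\lambda h=0$ has a positive solution. Let $(X_t)$ be the transient diffusion with transition density $e^{\lambda t}p(t,x,y)h(y)/h(x)$, and set
\[
v(t)=\sup_{x\in K}\PP_x(X_t\in K).
\]
By the local Harnack inequality, $\sum_n\sup_{[n,n+1]}v<\infty$, and it suffices to prove that $v(t)\le C(1+t)^{-3/2}$.

Choose a connected precompact open set $A\supset K$ with smooth boundary. Let $\sigma$ be the time of the first return to $K$ after the first exit from $A$. By transience and the strong maximum principle,
\[
\vartheta:=\sup_{x\in K}\PP_x(\sigma<\infty)<1.
\]
We claim that, for all $x\in K$ and $n\ge0$,
\begin{equation}\label{return}
\PP_x(n\le\sigma<n+1)\le C(1+n)^{-3/2}.
\end{equation}
The exit time from $A$ has an exponential tail. So it suffices to prove the same bound for the hitting time of $K$, starting from a point $x'\in\partial A\cap E_i$.

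Up to bounded factors $h(y)/h(x')$, the law of the time and place of this hit is the Feynman--Kac hitting measure of $\partial E_i$ for the operator $L+\lambda$. That measure is the same for $L_i+\lambda$ on $M_i$. Let $p_i$ be the heat kernel of $L_i$, and let $U_i\subset M_i$ be a fixed precompact open set. The strong Markov property on $M_i$ shows that the mass of the time interval $[n,n+1)$ is at most
\[
Ce^{\lambda(n+2)}\int_{U_i}p_i(n+2,x',y)\,dy.
\]
By Theorem \ref{T1}, this is at most $C(1+n)^{-3/2}$, which proves \eqref{return}.

If $X_0,X_t\in K$ and $\sigma>t$, then $X$ has not left $A$ by time $t$. Hence
\[
v(t)\le Ce^{-ct}+\sup_{x\in K}\EE_x[v(t-\sigma);\sigma\le t].
\]
Choose $\varepsilon\in(0,1)$ such that $\vartheta':=\vartheta(1-\varepsilon)^{-3/2}<1$, and put
\[
\Psi(t)=\sup_{s\le t}(1+s)^{3/2}v(s)<\infty.
\]
The event $\{\sigma\le\varepsilon t\}$ contributes at most $\vartheta'\Psi(t)(1+t)^{-3/2}$ to the expectation. By \eqref{return}, the event $\{\varepsilon t<\sigma\le t\}$ contributes at most
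\[
C(1+\varepsilon t)^{-3/2}\sum_n\sup_{[n,n+1]}v\le C(1+t)^{-3/2}.
\]
Thus $\Psi(t)\le C+\vartheta'\Psi(t)$, and $\Psi$ is bounded.
\end{proof}

\end{document}
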